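\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\rec}{rec}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
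\newcommand{\m}{\mathfrak m}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\rb}{\overline r}
\newcommand{\rhob}{\overline\rho}
\newcommand{\wv}{\widetilde v}
\newcommand{\Rloc}{R^{\mathrm{loc}}}

\title[The Taylor--Wiles method without adequacy]{On the Taylor--Wiles method for Galois representations with inadequate residual image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Taylor--Wiles systems for definite unitary groups of any rank, assuming of the residual image only that it is absolutely irreducible over the cyclotomic extension. This gives integral $R=\bbT$, complete intersection and freeness theorems with no adequacy hypothesis, for every odd prime $l$ and, under two auxiliary conditions, for $l=2$. In place of diamond operators we use a formal deformation of the universal unramified representation of a $q$-adic general linear group.
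\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The purpose of this paper is to remove the adequacy hypothesis from the Taylor--Wiles method for unitary groups, while keeping the integral conclusions of the method.

Let $F$ be a CM field and let $\rhob:G_F\to\GL_n(k)$ be a conjugate self-dual representation in characteristic $l$, attached to a module $M$ of automorphic forms. A deformation ring $R$ acts on $M$ through a Hecke algebra $\bbT$. The Taylor--Wiles--Kisin method exhibits $M$ as the base change to $R$ of a maximal Cohen--Macaulay module over a power series ring over the local deformation rings. Automorphy lifting theorems use only the support of this module. When the local rings are smooth it gives much more: $R=\bbT$, this ring is a complete intersection, and $M$ is free over it \cite{Dia97}.

Thorne \cite{Tho12} showed that the method applies if $\rhob(G_{F(\zeta_l)})$ is \emph{adequate}. This asks that certain cohomology groups of the image vanish and that its semisimple elements span the matrix algebra. It follows from absolute irreducibility if $l\geq 2(n+1)$, and often for smaller $l$ \cite{GHT17}, but each of the two requirements can fail \cite{Gur12}, \cite{GHT17}. The variants in \cite{Tho17} and \cite{Whi22} retain both. In rank two, some inadequate images have been treated by other means, for example in \cite{KT17} and \cite{DT26}. In higher rank, the patching arguments of \cite{NT23} and \cite{Tho22} need no residual hypothesis, but they describe $R$ only near an automorphic point of characteristic zero.

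We prove (Theorem \ref{patch}) that the patched module exists as soon as $\rhob|_{G_{F(\zeta_{l^\infty})}}$ is absolutely irreducible. The prime $l$ may be small or divide $n$, and $F$ may contain $\zeta_l$. For $l=2$ we add two auxiliary conditions, of the kind that appear in \cite{Tho17}. The $R=\bbT$, complete intersection and freeness statements follow (Theorem \ref{RT}), as does a minimal automorphy lifting theorem (Theorem \ref{lifting}). We prove nothing about reducible $\rhob$.

At an auxiliary place with Frobenius lift $\phi$ and tame generator $\sigma$, we allow ramification of the form
\[ \rho(\sigma)=1+z\rho(\phi), \]
where $z$ is a new variable. Nothing is assumed about $\rhob(\phi)$, which need not be semisimple. A dual Selmer class $y$ is killed by such a place if $\tr(y(\phi)\rhob(\phi))\neq0$. There are enough places simply because a deformation of an absolutely irreducible representation is determined by its trace.

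The difficulty is to find $z$ on the automorphic side, where it is not a diamond operator. We obtain it by deforming the permutation representation of $\GL_n(F_v)$ on the set of lattices. To first order the deformation is a degree one element of Venkatesh's derived Hecke algebra \cite{Ven19}. We show that it extends to high order by restricting to the fixed points of a torus, a device which comes from \cite{TV16} and \cite{Ven19}. We then prove the displayed formula modulo $z^2$, which is enough for patching. For residually regular semisimple Frobenius, this formula is close to the reciprocity law of \cite{Ven19}.

Section 1 fixes the deformation problems, and Section 2 carries out the Galois cohomology. Section 3, which is purely local, constructs the deformation of the permutation representation. In Section 4 we apply it to automorphic forms, prove the reciprocity law and patch. The consequences are drawn in Section 5.

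\section*{Notation}

Throughout, $l$ is any prime and $\cO$ is the ring of integers of a sufficiently large finite extension of $\bbQ_l$, with residue field $k$. The cyclotomic character is $\epsilon$, and $F_\infty=F(\zeta_{l^\infty})$. Frobenius elements are geometric, and correspond to uniformizers under the Artin map. We write $h^i$ for $\dim_kH^i$, and $\disc(\gamma)$ for the discriminant of the characteristic polynomial of a matrix $\gamma$.

We use two theorems of Carayol \cite{Cay94} on residually absolutely irreducible representations over complete local rings with finite residue field. Such a representation is determined by its trace, and it can be defined over the closed subring generated by its traces. Both hold in every residue characteristic.

\section{Deformations of Galois representations}

Let $F$ be an imaginary CM field with totally real subfield $F^+$. Until Theorem \ref{lifting} we assume that $F/F^+$ is unramified at all finite places. Let $S$ be a finite set of finite places of $F^+$ which split in $F$, containing those above $l$. For each $v\in S$ choose a place $\wv$ of $F$ above it. Put
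\[ \mu=\epsilon^{1-n}\delta_{F/F^+}^n,\qquad d_0=[F^+:\bbQ]\,n(n-1)/2, \]
where $\delta_{F/F^+}$ is the quadratic character of $F/F^+$.

Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,j\}$ be the group of \cite{CHT08}, with multiplier $\nu$. Fix $\rb:G_{F^+,S}\to\cG_n(k)$ with $\nu\circ\rb=\overline\mu$ and $\rb^{-1}(\cG_n^0(k))=G_{F,S}$. Let $\rhob:G_{F,S}\to\GL_n(k)$ be the resulting representation, and let $\ad\rb$ be $M_n(k)$ with the adjoint action of $G_{F^+,S}$. For each complex conjugation $c$ we have $\rb(c)=(A_c,1)j$ with $A_c$ symmetric. The following is assumed in Sections 1, 2 and 4 and in Theorem \ref{RT}.

\begin{hypothesis}\label{hyp}
The representation $\rhob|_{G_{F_\infty}}$ is absolutely irreducible. If $l=2$, then $\sqrt{-1}\in F$ and some $A_c$ has a non-zero diagonal entry.
\end{hypothesis}

The condition on $A_c$ is automatic if $n$ is odd.

For $v\in S$, fix a local deformation problem for $\rhob|_{G_{F_{\wv}}}$ in the sense of \cite[\S3]{Tho12}. We assume that its lifting ring $R_v$ is $\cO$-flat, of dimension $1+n^2$ if $v\nmid l$ and $1+n^2+[F_{\wv}:\bbQ_l]n(n-1)/2$ if $v\mid l$. Then $\Rloc=\widehat\bigotimes_{v\in S}R_v$ has dimension $1+n^2\#S+d_0$.

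Call a lift $\rho$ of $\rhob$ \emph{polarizable} if it extends to a lift of $\rb$ with multiplier $\mu$. By \cite[Lemma 2.1.1]{CHT08}, an extension amounts to a perfect symmetric pairing such that
\[ \langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle. \]
A perfect pairing with this equivariance exists if and only if $\tr\rho(cgc)=\mu(g)\tr\rho(g^{-1})$ for all $g$. It is then unique up to a unit, by Schur's lemma, so its transpose is a scalar multiple of it. Hence polarizability is a closed condition.

Let $Q$ be a finite set of split places outside $S$. We write $R_Q$ for the universal ring of polarizable deformations of $\rhob$ which are unramified outside $S\cup Q$ and satisfy the chosen conditions at $S$. There is no condition at $Q$. This ring is topologically generated by traces. We put $R=R_\emptyset$, and choose universal lifts $\rho$ compatibly with the maps $R_Q\to R$. This makes $R$ an $\Rloc$-algebra.

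Let $R_Q^\square$ classify tuples $(r;\alpha_v)_{v\in S}$ up to simultaneous conjugation by matrices congruent to $1$. Here $r$ is a lift of $\rb$ with multiplier $\mu$ satisfying the same local conditions, and $\alpha_v\in\GL_n$ is congruent to $1$. The lifts $\alpha_v^{-1}r|_{G_{F_{\wv}}}\alpha_v$ make $R_Q^\square$ an $\Rloc$-algebra. There are isomorphisms
\begin{equation}\label{frame}
R_Q^\square\cong R_Q[[y_1,\dots,y_{n^2\#S}]],
\end{equation}
compatible with $R_Q\to R$. Indeed, once $\rho$ is fixed it remains to choose the scalar in the pairing and the $\alpha_v$, modulo scalar matrices. We remove the last ambiguity by normalizing one diagonal entry of one $\alpha_v$. This argument is valid also for $l=2$.

\section{Galois theory}

\begin{definition}
An \emph{auxiliary place} is a place $v\notin S$ of $F^+$, split in $F$, whose residue cardinality $q_v$ is $1$ modulo $l$. It comes with a place $\wv\mid v$, a decomposition group $G_{F_{\wv}}\subset G_F$, a Frobenius lift $\phi_v$, and an element $\sigma_v$ of inertia which generates its maximal pro-$l$ quotient.

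For a finite set $Q$ of auxiliary places, let $z=(z_v)_{v\in Q}$ be variables. Let $I_Q\subset R_Q[[z]]$ be the ideal generated by the entries of the matrices
\[ \rho(\sigma_v)-1-z_v\rho(\phi_v),\qquad v\in Q. \]
\end{definition}

Thus $R_Q[[z]]/(I_Q,z)=R$. Put
\[ V=\ker\Big(H^1(G_{F^+,S},\ad\rb(1))\to\bigoplus_{v\mid\infty}H^1(F_v^+,\ad\rb(1))\Big). \]
For $g\in G_{F_\infty}$, the formula $\ell_g(y)=\tr(y(g)\rhob(g))$ vanishes on coboundaries, so it defines a linear form on $V$.

\begin{lemma}\label{dual}
The space $V_0=\bigcap_{g\in G_{F_\infty}}\ker\ell_g$ has dimension at most $h^0(G_{F^+,S},\ad\rb(1))$.
\end{lemma}
\begin{proof}
Let $y\in V_0$. The representation $(1+\varepsilon y)\rhob$ of $G_{F_\infty}$ over $k[\varepsilon]/(\varepsilon^2)$ has the same trace as $\rhob$. By Carayol's theorem and Schur's lemma, $y$ restricts to a coboundary on $G_{F_\infty}$. The invariants of $G_{F_\infty}$ in $\ad\rb(1)$ are the scalars, so
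\[ V_0\subset H^1(\Gamma,k(\overline\epsilon\,\delta_{F/F^+})),\qquad\Gamma=\Gal(F_\infty/F^+). \]
If $l$ is odd, then $\Gamma$ is the product of $\bbZ_l$ and a finite group of order prime to $l$. This $H^1$ then has the same dimension as the corresponding $H^0$.

If $l=2$, then $\Gamma\cong\bbZ_2\times\{1,c\}$ and $h^0=1$. The class of $y\in\Hom(\Gamma,k)$ is trivial at the real place of $c$ exactly when $y(c)A_c$ has the form $B+{}^tB$. By Hypothesis \ref{hyp}, this forces $y(c)=0$. So $\dim V_0\leq1$.
\end{proof}

\begin{proposition}\label{generators}
There are an integer $s\geq d_0$, elements $g_1,\dots,g_s\in G_{F_\infty}$ and a finite quotient $H$ of $G_{F,S}$ with the following property. Let $Q=\{v_1,\dots,v_s\}$ be a set of distinct auxiliary places such that $\phi_{v_i}$ and $g_i$ have the same image in $H$. Then $R_Q^\square[[z]]/I_Q$ is topologically generated over $\Rloc$ by $s-d_0$ elements.
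\end{proposition}
\begin{proof}
Choose the $g_i$ so that $\bigcap_i\ker\ell_{g_i}=V_0$. Choose $H$ so that $\rhob$, $\overline\epsilon$ and the restrictions of cocycles representing a basis of $V$ factor through it.

Define subspaces $L_v\subset H^1(F_v^+,\ad\rb)$ as follows. Take $L_v=0$ for $v\in S$, the whole space for $v\mid\infty$, and
\[ L_v=\{x:\ x(\sigma_v)\in k\cdot\rhob(\phi_v)\}\qquad(v\in Q). \]
Take the unramified classes at all other places. For a point of $R_Q^\square[[z]]/I_Q$ over $k[\varepsilon]/(\varepsilon^2)$, the value of $z_v$ is determined by that of $\rho(\sigma_v)$. The relative tangent space over $\Rloc$ therefore has dimension
\[ h^1_L(\ad\rb)+\sum_{v\in S}h^0(F_v^+,\ad\rb)-h^0(G_{F^+,S},\ad\rb). \]

For $v\in Q$, the map $x\mapsto x(\sigma_v)$ surjects onto the centralizer of $\rhob(\phi_v)$, and its kernel is the unramified subspace. So $\dim L_v-h^0(F_v^+,\ad\rb)=1$. By local duality, $L_v^\perp$ consists of the unramified classes $y$ with $\tr(y(\phi_v)\rhob(\phi_v))=0$. It follows that the dual Selmer group is $V_0$.

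For $v\mid\infty$, cocycles correspond to first order deformations of the symmetric matrix $A_c$. They form a space of dimension $n(n+1)/2$, so $\dim L_v-h^0(F_v^+,\ad\rb)=-n(n-1)/2$.

The Greenberg--Wiles formula \cite[8.7.9]{NSW08} now shows that the relative tangent space has dimension
\[ \dim V_0-h^0(G_{F^+,S},\ad\rb(1))+s-d_0. \]
Lemma \ref{dual} completes the proof.
\end{proof}

\section{Smooth representation theory of $q$-adic $\GL_n$}

In this section $L$ is a finite extension of $\bbQ_p$, $p\neq l$, with uniformizer $\varpi$ and residue field $\bbF_q$. Let $G=\GL_n(L)$ and $K=\GL_n(\cO_L)$. Let $\Iw$ be the standard Iwahori subgroup and $\Iw_1$ its pro-$p$ radical. Let $T$ be the diagonal torus, with coordinate cocharacters $\varepsilon_i$, and let $T_0\cong(\bbF_q^\times)^n$ be its subgroup of Teichm\"uller elements.

Fix $a\geq1$ with $q\equiv1\bmod l^a$, and a surjection $\log:\bbF_q^\times\to\bbZ/l^a$. Put $A=\cO/l^a$. Let $X=G/K$ be the set of lattices in $L^n$, with base point $x_0=\cO_L^n$, and let $P=A[X]$. In the category of smooth $A[G]$-modules, Frobenius reciprocity and Shapiro's lemma give
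\begin{equation}\label{ext}
\Ext^i(P,P)=H^i(K,P)=\bigoplus_{x\in K\backslash X}H^i(K_x,A),
\end{equation}
where $K_x$ is the stabilizer of $x$. The component at $x$ is obtained by restricting to $K_x$ and taking the coefficient of $x$. Let $h\in\Ext^1(P,P)$ be the class supported on the orbit of lattices $x\subset x_0$ of colength one, where it is given by $\log$ of the character of $K_x$ on $x_0/x$.

By a \emph{deformation of length $m$} of $P$ we mean a smooth $A[z][G]$-module $\cP$, killed by $z^m$, with an isomorphism $\cP/z\cP\cong P$, such that $z^i$ induces an isomorphism $P\to z^i\cP/z^{i+1}\cP$ for each $i<m$. The class of a deformation of length two is represented by the cocycle $\gamma\mapsto z^{-1}(\gamma-1)\widetilde x_0$ on $K$, where $\widetilde x_0$ lifts $[x_0]$.

\begin{theorem}\label{deform}
Let $m\geq2$, and suppose that $q\equiv1\bmod l^{am}$ and $q>9$. Then $P$ has a deformation $\cP$ of length $m$ such that $\cP/z^2\cP$ has class $h$.
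\end{theorem}

We first study the action of $T_0$. For a lattice $x$, the order $\{t\in\cO_L^n:tx\subset x\}$ is a product of local rings with residue field $\bbF_q$. The stabilizer $D_x$ of $x$ in $T_0$ therefore consists of the elements which are constant on the blocks of some partition of $\{1,\dots,n\}$. In particular, $D_x$ is a direct factor of $T_0$, and $D_x\cap D_{x'}$ is a direct factor of $D_x$. The fixed set $X^{T_0}$ is a single free orbit of the group $\Lambda$ generated by the $\varepsilon_i(\varpi)$. For an abelian group $D$, write $D^{(i)}$ for its subgroup of $l^{ai}$-th powers.

\begin{lemma}\label{trivial}
Every deformation $\cP$ of length $j$ is isomorphic to $P[z]/(z^j)$ as a deformation of $A[T_0^{(j-1)}]$-modules.
\end{lemma}
\begin{proof}
Fix $x\in X$. We show by induction on $i\leq j$ that $[x]$ has a lift to $\cP/z^i\cP$ which is fixed by $D_x^{(i-1)}$. The obstruction to lifting such a vector one step further, with the same invariance, lies in
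\[ H^1(D_x^{(i-1)},P)=\bigoplus_{x'}\Hom\big((D_x\cap D_{x'})^{(i-1)},A\big), \]
the sum being over orbits. Since $l^aA=0$, every such class vanishes on $D_x^{(i)}$. This proves the claim.

The stabilizer of $x$ in $T_0^{(j-1)}$ is $D_x^{(j-1)}$. Choosing one lift for each orbit gives an equivariant map $P[z]/(z^j)\to\cP$, which is an isomorphism on graded pieces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
It suffices to extend any deformation $\cP$ of length $j$, where $2\leq j<m$, to length $j+1$. Consider the exact sequence
\begin{equation}\label{two}
0\to P\xrightarrow{z^{j-1}}\cP\xrightarrow{\ z\ }\cP\to P\to0,
\end{equation}
and let $o\in\Ext^2(P,P)$ be its class. Then $\cP$ extends if and only if $o=0$. Indeed, $o$ is the obstruction to lifting the class of $0\to P\to\cP\to z\cP\to0$ from $\Ext^1(z\cP,P)$ to $\Ext^1(\cP,P)$. Given a lift $0\to P\to\cP'\to\cP\to0$, the inverse image of $z\cP$ is identified with $\cP$, and we let $z$ act on $\cP'$ as the composite $\cP'\to\cP\subset\cP'$. Conversely, an extension of the deformation provides such a lift.

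By the Cartan decomposition, we can take the representatives $x$ in \eqref{ext} to lie in $X^{T_0}$. We claim that
\[ H^2(K_x,A)\to H^2(T_0,A) \]
is injective. The group $K_x$ is an extension of a group $\prod_{i=1}^r\GL_{n_i}(\bbF_q)$ by a pro-$p$ group. As $q>9$, each $\SL_{n_i}(\bbF_q)$ is perfect with trivial Schur multiplier \cite{Ste81}. So every class in $H^2(K_x,A)$ is inflated from $(\bbF_q^\times)^r$ by the determinants. The map $T_0\to(\bbF_q^\times)^r$ has a section, and the claim follows.

We must therefore show that $o_x=0$ for each $x\in X^{T_0}$. Here $o_x\in H^2(T_0,A)$ is obtained from \eqref{two} by restricting to $T_0$, pulling back along $1\mapsto[x_0]$, and pushing out along the coefficient of $x$.

Put $D=T_0^{(j-1)}$. For an $A[T]$-module $N$, let $\Br(N)$ be the image of the map $N^D\to N_D$ from invariants to coinvariants. This is an additive functor on $A[T]$-modules. Every $D$-orbit outside $X^{T_0}$ has cardinality divisible by $(q-1)/l^{a(j-1)}$, hence by $l^a$. So $\Br(P)=A[X^{T_0}]$.

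By Lemma \ref{trivial}, the complex \eqref{two} is contractible as a complex of $A[D]$-modules. It remains exact after applying either $(-)^D$ or $\Br$. The sequence of $D$-invariants maps both to \eqref{two} and to
\begin{equation}\label{brauer}
0\to\Br(P)\to\Br(\cP)\xrightarrow{\ z\ }\Br(\cP)\to\Br(P)\to0.
\end{equation}
The vector $[x_0]$ lies in $P^D$, and on $P^D$ the coefficient of $x$ factors through $\Br(P)$. Hence $o_x$ can equally be computed from \eqref{brauer}.

By Lemma \ref{trivial} again, $\Br(\cP)$ is a deformation of length $j$ of $A[X^{T_0}]$. It is therefore free of rank one over the commutative ring $B_j=A[\Lambda][z]/(z^j)$. Since $T_0$ commutes with $\Lambda$, it acts through a homomorphism $T_0\to1+zB_j$. The abelian group $1+zB_{j+1}$ is killed by $l^{aj}$, and so by $q-1$. As $T_0$ is a free $\bbZ/(q-1)$-module, the homomorphism lifts to $1+zB_{j+1}$. Thus $\Br(\cP)$ extends to length $j+1$, the class of \eqref{brauer} vanishes, and $o_x=0$.
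\end{proof}

We next recall some standard facts about the Hecke algebra of $\Iw_1$ over $\cO$; see \cite[\S2.2]{ACC23}. For $t\in T$ whose entries have non-increasing valuations, the operators $[\Iw_1t\Iw_1]$ are invertible and multiplicative in $t$. They extend to a homomorphism $\theta$ from $T$ to the units of the Hecke algebra. Let $\pi$ be an irreducible smooth $\Ql$-representation of $G$, let $w\in W_L$, and let $b=\Art^{-1}(w)$. Then
\begin{equation}\label{centre}
\sum_{i=1}^n|b|^{1-i}\theta(\varepsilon_i(b))=\tr\rec(\pi\otimes|\det|^{(1-n)/2})(w)\quad\text{on }\pi^{\Iw_1}.
\end{equation}
Put $\theta_i=\theta(\varepsilon_i(\varpi))$.

\begin{lemma}\label{firstorder}
Let $\cP$ be the deformation of length two with class $h$, and let $\widetilde x_0\in\cP^{\Iw_1}$ lift $[x_0]$. If $u\in\bbF_q^\times$ has $\log u=1$, then
\[ (\varepsilon_i(u)-1)\widetilde x_0=z\,\theta_i\widetilde x_0\qquad(1\leq i\leq n). \]
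\end{lemma}
\begin{proof}
The lift exists because $\Iw_1$ is pro-$p$. The left side equals $zf$ for some $f\in P^{\Iw_1}$. The orbits of $\Iw_1$ on $X$ are the same as those of $\Iw$, and are represented by the points of $X^{T_0}$. The coefficient of $f$ at such a point depends only on the class $h$. It is $1$ at $\varepsilon_i(\varpi)x_0$ and $0$ at the others. So $f$ is the characteristic function of $\Iw\varepsilon_i(\varpi)x_0$.

Since $q=1$ in $A$, the Hecke algebra of $\Iw$ over $A$ is the group algebra of $\Lambda\rtimes S_n$, and $P^{\Iw}$ is its permutation module on $(\Lambda\rtimes S_n)/S_n$. Hence $f=\theta_i[x_0]$.
\end{proof}

\section{Automorphic forms on definite unitary groups}

Now let $G$ be a unitary group in $n$ variables for $F/F^+$, compact at infinity and quasi-split at all finite places, as in \cite[\S6]{Tho12}. At split places we identify it with $\GL_n$. Let $U=\prod_vU_v$ be an open compact subgroup of $G(\bbA_{F^+}^\infty)$, hyperspecial outside $S$, such that each finite group $t^{-1}G(F^+)t\cap U$ has order prime to $l$.

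Let $W$ be a $U_S$-stable $\cO$-lattice in the tensor product of an algebraic representation and a finite-dimensional smooth representation of $U_S$. For an open subgroup $U'\subset U$ containing $U_S$, and an $\cO$-module $A$, consider the functions
\[ f:G(F^+)\backslash G(\bbA_{F^+}^\infty)\to W\otimes_\cO A,\qquad f(gu)=u_S^{-1}f(g)\quad(u\in U'). \]
The formation of this space commutes with $\otimes_\cO A$. Fix an idempotent operator on the union of these spaces for $A=\cO$ which commutes with $G(\bbA_{F^+}^{\infty,S})$, for example the identity or an ordinary projector. We write $S(U',A)$ for its image at level $U'$.

Let $\m$ be the maximal ideal attached to $\rhob$ in the algebra of unramified Hecke operators at split places. By the Chebotarev density theorem, omitting finitely many places does not change the localizations at $\m$. Put
\[ M=S(U,\cO)_\m, \]
and let $\bbT$ be the Hecke algebra acting faithfully on $M$. We assume that $M\neq0$.

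Each eigenform in $S(U',\cO)_\m\otimes\Ql$ has an irreducible Galois representation lifting $\rhob$. It has distinct Hodge--Tate weights, is unramified at the places outside $S$ where $U'$ is hyperspecial, and is compatible with the local Langlands correspondence at split places \cite{Lab11}, \cite[Theorem 2.1.1]{BLGGT14}. It is polarizable by \cite{BC11}. None of these results restricts $l$. We assume that the rings $R_v$ have been chosen so that all these representations satisfy the local conditions at $S$.

The Hecke algebras are reduced and $\cO$-flat. Carayol's theorem therefore gives an action of $R_Q$ on $S(U',\cO)_\m$ whenever $U'$ differs from $U$ only at $Q$. In particular we have a surjection $R\to\bbT$.

\begin{theorem}\label{patch}
There are an integer $g\geq0$, a surjection of $\Rloc$-algebras
\[ R_\infty=\Rloc[[x_1,\dots,x_g]]\to R, \]
and a finite $R_\infty$-module $M_\infty$ of depth $\dim R_\infty$, such that $M_\infty\otimes_{R_\infty}R\cong M$.
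\end{theorem}

The proof occupies the rest of this section.

\subsection*{Auxiliary places}

Fix $N\geq2$ and put $A=\cO/l^N$. Let $Q$ be a finite set of auxiliary places with $q_v\equiv1\bmod l^{N^2}$. At $v\in Q$ we take $\varpi=\Art^{-1}(\phi_v)$, and normalize $\log$ to take the value $1$ on the residue class of $\Art^{-1}(\sigma_v)$. Theorem \ref{deform}, with $a=m=N$, provides a deformation $\cP_v$, whose variable we call $z_v$. Put
\[ \cP_Q=\bigotimes_{v\in Q}\cP_v,\qquad\cS=\varinjlim_{U'_Q}S(U^QU'_Q,A)_\m,\qquad M_{Q,N}=\Hom_{A[G_Q]}(\cP_Q,\cS), \]
where $G_Q=\prod_{v\in Q}\GL_n(F_{\wv})$. The variables act on $M_{Q,N}$ through $\cP_Q$.

\begin{proposition}\label{finite}
\begin{enumerate}
\item $M_{Q,N}$ is free over $A[z_v:v\in Q]/(z_v^N:v\in Q)$, of rank equal to the $\cO$-rank of $M$.
\item The ring $R_Q[[z]]$ acts on $M_{Q,N}$. We have $M_{\emptyset,N}=M/l^N$, and there are equivariant isomorphisms $M_{Q,N}/z_v\cong M_{Q-\{v\},N}$.
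\item For $v\in Q$ and $j\geq0$, the element
\[ \tr\big((\rho(\sigma_v)-1-z_v\rho(\phi_v))\rho(\phi_v)^j\big) \]
annihilates $M_{Q,N}/z_v^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the assumption on $U$, the $U_Q$-module $\cS$ is a direct summand of a sum of modules coinduced from the trivial subgroup. So $H^i(U_Q,\cS)=0$ for $i>0$. It follows that $\Hom_{A[G_Q]}(-,\cS)$ is exact on modules having a finite filtration with graded pieces $A[G_Q/U_Q]$. It takes each graded piece to $M/l^N$. Applying it to multiplication by $z_v^i$, we find
\begin{equation}\label{quotient}
M_{Q,N}/z_v^i=\Hom_{A[G_Q]}(\cP_Q[z_v^i],\cS)\cong\Hom_{A[G_Q]}(\cP_Q/z_v^i,\cS).
\end{equation}
This gives the isomorphisms in (2). Part (1) follows by Nakayama's lemma and a count of lengths.

The module $\cP_Q$ is generated by finitely many vectors fixed by $\prod_{v\in Q}\Iw_1$. Evaluation on these embeds $M_{Q,N}$, Hecke equivariantly, in a sum of copies of $S(U^Q\prod_v\Iw_1,A)_\m$. This defines the action of $R_Q$. The isomorphisms are equivariant because $R_Q$ is generated by Frobenius traces.

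For (3), use \eqref{quotient} to view an element of $M_{Q,N}/z_v^2$ as a $\GL_n(F_{\wv})$-equivariant map
\[ f:\cP_v/z_v^2\to\Hom_{A[G_{Q-\{v\}}]}(\cP_{Q-\{v\}},\cS). \]
It is determined by its values on the $\Iw_1$-fixed vectors $\widetilde x_0$ and $z_v\widetilde x_0$. By \eqref{centre} and the congruence $q_v\equiv1\bmod l^N$, the following identities hold on the $\Iw_1$-invariants of the target:
\[ \tr\rho(\phi_v)^{j+1}=\sum_i\theta_i^{j+1},\qquad \tr\big((\rho(\sigma_v)-1)\rho(\phi_v)^j\big)=\sum_i\theta_i^j(\varepsilon_i(u)-1). \]
Here $u$ is the residue class of $\Art^{-1}(\sigma_v)$. By Lemma \ref{firstorder}, the operator $\sum_i\theta_i^j(\varepsilon_i(u)-1-z_v\theta_i)$ kills both vectors. This proves (3).
\end{proof}

We pass to the limit with an ultrafilter, as in \cite{Sch18}. An \emph{auxiliary sequence} is a sequence $v=(v_N)_{N\geq2}$ of auxiliary places with $q_{v_N}\equiv1\bmod l^{N^2}$. From now on $Q$ denotes a finite set of auxiliary sequences whose $N$-th terms form a set $Q_N$ of distinct places. Fix a non-principal ultrafilter $\mathcal U$, and define by ultraproducts
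\[ \cR^Q=\varprojlim_j\prod_{\mathcal U}R_{Q_N}[[z]]/\mathfrak n^j,\qquad M^Q=\varprojlim_j\prod_{\mathcal U}M_{Q_N,N}/(l,z)^j, \]
where $\mathfrak n$ denotes the maximal ideal.

The embedding dimension of $R_{Q_N}$ is bounded independently of $N$, so $\cR^Q$ is a complete Noetherian local ring. By Proposition \ref{finite}, it acts on $M^Q$, and $M^Q$ is finite free over $\cO[[z]]$. We have $M^Q/z_v\cong M^{Q-\{v\}}$ and $M^\emptyset=M$.

A sequence $\gamma=(\gamma_N)$ in $G_F$ defines a matrix $\rho(\gamma)\in\GL_n(\cR^Q)$. For an auxiliary sequence $v$, write $\Phi_v$ and $\Sigma_v$ for the matrices defined by $(\phi_{v_N})$ and $(\sigma_{v_N})$. They commute, by the tame relation and the fact that $q_{v_N}\to1$ in $\bbZ_l$.

\begin{lemma}\label{cheb}
Let $\gamma$ be a sequence in $G_{F_\infty}$ and let $H$ be a finite quotient of $G_{F,S}$. There is an auxiliary sequence $v$ such that $\Phi_v=\rho(\gamma)$ in $\GL_n(\cR^Q)$, and $\phi_{v_N}=\gamma_N$ in $H$ for all $N$. For each $N$, any finite set of places can be avoided.
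\end{lemma}
\begin{proof}
Apply the Chebotarev density theorem to the extension of $F$ cut out by $H$, by $\zeta_{l^{N^2}}$, and by the universal lift over $R_{Q_N}/\mathfrak n^N$. The places of $F$ which are split over $F^+$ have density one.
\end{proof}

\subsection*{A reciprocity law}

Proposition \ref{finite}(3) is an identity of traces. We need the corresponding identity of matrices.

\begin{lemma}\label{regular}
Let $v\in Q$, and suppose that $\disc(\Phi_v)$ acts injectively on $M^{Q-\{v\}}$. Then the entries of $\Sigma_v-1-z_v\Phi_v$ annihilate $M^Q/z_v^2$.
\end{lemma}
\begin{proof}
The entries of $\Sigma_v-1$ annihilate $M^Q/z_v$, and $z_v$ is injective on $M^Q$. So $\Sigma_v-1-z_v\Phi_v=z_vY$ for a unique matrix $Y$ of endomorphisms of $M^Q$. Its entries commute with one another and with $\cR^Q$.

Let $B$ be the commutative algebra of endomorphisms of $M^Q/z_v$ generated by these entries and $\cR^Q$. In $M_n(B)$ the matrix $Y$ commutes with $\Phi_v$. Moreover $\tr(Y\Phi_v^j)=0$ for all $j\geq0$, by Proposition \ref{finite}(3).

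After inverting $\disc(\Phi_v)$ and making a finite \'etale cover, we can diagonalize $\Phi_v$, with eigenvalues whose differences are units. Then $Y$ is diagonal, and the trace identities force $Y=0$. Thus a power of $\disc(\Phi_v)$ kills $Y$ in $M_n(B)$. By hypothesis, $Y=0$ there.
\end{proof}

A given open coset in $G_{F_\infty}$ need not contain an element whose discriminant is injective on $M$. We get around this by first deforming $M$ along one extra sequence. We need two lemmas, of which the first is due to Choi, Huang, Li and Sze \cite{CHLS12}.

\begin{lemma}\label{torus}
Over an algebraically closed field $C$ of characteristic zero, every coset of a maximal torus in $\GL_n(C)$ contains an element with distinct eigenvalues.
\end{lemma}
\begin{proof}
Take the diagonal torus and the coset of $\gamma$. The polynomial $f(t)=\det(\diag(t_1,\dots,t_n)-\gamma)$ has degree one in each variable, so it is square-free, and $f(0)\neq0$. The substitution $t\mapsto Xt$ is an automorphism of $C[X^{\pm1},t]$. Hence $f(Xt)$ is square-free, and therefore separable, in $C(t)[X]$. Its roots are the eigenvalues of $\gamma\diag(t)^{-1}$.
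\end{proof}

\begin{lemma}\label{sen}
There is an element $g_0\in G_{F_\infty}$ such that, for every homomorphism $\bbT\to\Ql$, the $n$ eigenvalues of $g_0$ in the associated representation are linearly independent over $\bbQ$.
\end{lemma}
\begin{proof}
Let $\rho_1,\dots,\rho_r$ be the representations in question. Let $\mathfrak g$ be the Lie algebra of the image of $G_F$ in $\epsilon\oplus\bigoplus_i\rho_i$, and let $\mathfrak g_1=\ker d\epsilon$ be that of the image of $G_{F_\infty}$. The $G_F$-module $\mathfrak g$ is semisimple, so $\mathfrak g=\mathfrak g_1\oplus\bbQ_l\xi$ with $\xi$ invariant. By Schur's lemma, $\xi$ is scalar on each $\rho_i$.

By Sen's theorem \cite{Sen73}, the Hodge--Tate operator lies in $\mathfrak g\otimes\mathbb C_l$. As the Hodge--Tate weights are distinct, the polynomial $\disc\circ\,d\rho_i$ is non-zero on $\mathfrak g$, hence on $\mathfrak g_1$. Choose $\eta\in\mathfrak g_1$ with distinct eigenvalues on every $\rho_i$.

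If $\eta_1,\dots,\eta_n$ are the eigenvalues on one $\rho_i$ and $b\in\bbZ^n$ is non-zero, then $\sum_jb_j\exp(t\eta_j)$ is a non-zero analytic function of $t$ in a fixed small disc in $\bbQ_l$. It has finitely many zeros there. We take $g_0$ mapping to $\exp(t\eta)$, with $t$ outside the resulting countable set.
\end{proof}

\begin{proposition}\label{reciprocity}
Let $g\in G_{F_\infty}$ and let $H$ be a finite quotient of $G_{F,S}$. There is an auxiliary sequence $v$, with $\phi_{v_N}=g$ in $H$ for all $N$, such that the entries of $\Sigma_v-1-z_v\Phi_v$ annihilate $M^{\{v\}}/z_v^2$. For each $N$, any finite set of places can be avoided.
\end{proposition}
\begin{proof}
By Lemma \ref{cheb}, there is a sequence $w$ with $\Phi_w=\rho(g_0)$ in $\GL_n(R)$. Then $\disc(\Phi_w)$ is injective on $M$. Write $z=z_w$. By Lemma \ref{regular},
\[ \Sigma_w=1+z(\Phi_w+zZ)\quad\text{on }M^{\{w\}} \]
for a matrix $Z$ of endomorphisms. Let $B\subset\End(M^{\{w\}})$ be generated by $\cR^{\{w\}}$ and the entries of $Z$. It is commutative, and finite and torsion-free over $\cO[[z]]$.

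Let $\mathfrak q$ be a minimal prime of $B$. We claim that the eigenvalues of $\Sigma_w$ modulo $\mathfrak q$ are multiplicatively independent. Choose a domain $B'$, finite over $B/\mathfrak q$, containing the eigenvalues $\beta_1,\dots,\beta_n$ of $\Phi_w+zZ$. Since $B'$ is a finite extension of $\cO[[z]]$, there is an $\cO$-algebra map $B'\to\Ql$ killing $z$. As $M^{\{w\}}$ is a faithful finite $B$-module, the induced point of $B$ lies in the support of $M^{\{w\}}/z=M$. So the $\beta_i$ specialize to the eigenvalues of $g_0$ at a point of $\bbT$. A relation $\prod_i(1+z\beta_i)^{b_i}=1$ gives $\sum_ib_i\beta_i\in zB'$, and then $b=0$ by Lemma \ref{sen}. This proves the claim.

It follows that, as $b$ runs over any infinite arithmetic progression, the matrices $\Sigma_w^b$ modulo $\mathfrak q$ are Zariski dense in a maximal torus. By Lemma \ref{torus}, the linear recurrence sequence $\disc(\rho(g)\Sigma_w^b)\bmod\mathfrak q$ vanishes identically on no such progression. By the Skolem--Mahler--Lech theorem it has finitely many zeros. Choose $b$ so that this discriminant lies in no minimal prime of $B$. It then acts injectively on $M^{\{w\}}$, since this module is torsion-free over $\cO[[z]]$.

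The elements $\gamma_N=g\sigma_{w_N}^b$ lie in $G_{F_\infty}$ and have the same image as $g$ in $G_{F,S}$. Let $v$ be given by Lemma \ref{cheb}, applied to $\gamma$ and $Q=\{w\}$, with $v_N\neq w_N$. By Lemma \ref{regular}, the entries of $\Sigma_v-1-z_v\Phi_v$ annihilate $M^{\{v,w\}}/z_v^2$. Now reduce modulo $z_w$.
\end{proof}

\subsection*{A patching argument}

\begin{proof}[Proof of Theorem \ref{patch}]
Take $g_1,\dots,g_s$ and $H$ as in Proposition \ref{generators}. Apply Proposition \ref{reciprocity} to each $g_i$, obtaining a set $Q=\{v_1,\dots,v_s\}$ of termwise distinct auxiliary sequences. With the variables $y$ of \eqref{frame}, put
\[ \cR=\cR^Q[[y]],\qquad M_\infty=M^Q[[y]],\qquad S_\infty=\cO[[z,y]],\qquad\mathfrak a=(z,y). \]
Then $M_\infty$ is finite free over $S_\infty$, and $M_\infty/\mathfrak aM_\infty=M$. Let $I\subset\cR$ be generated by the entries of $\Sigma_v-1-z_v\Phi_v$ for $v\in Q$. We have $\cR/(I+\mathfrak a\cR)=R$.

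We claim that
\begin{equation}\label{square}
IM_\infty\subset\mathfrak a^2M_\infty.
\end{equation}
By freeness, $M^Q/(z)^2M^Q$ embeds in $\bigoplus_{v'\in Q}M^{\{v'\}}/z_{v'}^2$. The generators of $I$ attached to $v$ kill the summand $v'=v$, by construction. They kill the other summands because $z_v=0$ and $\Sigma_v=1$ there. This proves \eqref{square}.

Put $g=s-d_0$ and $R_\infty=\Rloc[[x_1,\dots,x_g]]$. By Proposition \ref{generators}, for each $N$ there is an $\Rloc$-algebra map $R_\infty\to R_{Q_N}^\square[[z]]$ which is surjective modulo $I_{Q_N}$. In the limit we obtain $R_\infty\to\cR$, surjective modulo $I$. This map need not itself be surjective, but it makes $M_\infty$ an $R_\infty$-module.

Let $J$ be the kernel of the surjection $R_\infty\to R$. Then $J\cR+I=\mathfrak a\cR+I$. By \eqref{square},
\[ JM_\infty\subset\mathfrak aM_\infty\subset JM_\infty+\mathfrak a^2M_\infty. \]
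Nakayama's lemma over $S_\infty$ gives
\begin{equation}\label{ideal}
JM_\infty=\mathfrak aM_\infty.
\end{equation}
Hence $M_\infty\otimes_{R_\infty}R=M$. By the topological form of Nakayama's lemma, $M_\infty$ is finite over $R_\infty$.

The image of $\cR$ in $\End(M_\infty)$ is thus a local ring which is finite over both $S_\infty$ and $R_\infty$. Depth is unchanged by finite local maps, so
\[ \depth_{R_\infty}M_\infty=\depth_{S_\infty}M_\infty=1+n^2\#S+s=\dim R_\infty.\qedhere \]
\end{proof}

\section{$R=\bbT$ theorems and automorphy lifting}

\begin{theorem}\label{RT}
Keep the assumptions of Section 4. In particular, the only assumption on the image of $\rb$ is Hypothesis \ref{hyp}.
\begin{enumerate}
\item The subset $\Spec\bbT\subset\Spec R$ is the inverse image of a union of irreducible components of $\Spec\Rloc$. If $\Spec\Rloc$ is irreducible, then $R$ is finite over $\cO$ and $R^{\mathrm{red}}=\bbT$.
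\item Suppose that each $R_v$ is formally smooth over $\cO$. Then $R\to\bbT$ is an isomorphism, $\bbT$ is a finite flat complete intersection over $\cO$, and $M$ is a free $\bbT$-module.
\item In the situation of (2), let $f:R\to\cO$ be a homomorphism with kernel $\wp$. Then $\#\wp/\wp^2=\#\cO/f(\operatorname{Ann}_\bbT\wp)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The support of $M_\infty$ is a union of irreducible components of $\Spec R_\infty$, and the support of $M$ is its inverse image in $\Spec R$. If this is all of $\Spec R$, then $R\to\bbT$ has nilpotent kernel. This proves (1).

In (2), the ring $R_\infty$ is regular, so $M_\infty$ is free over it by the Auslander--Buchsbaum formula. Hence $M$ is a non-zero free $R$-module, and $R=\bbT$. The ideal $\mathfrak a$ has $d=\dim R_\infty-1$ generators, which commute with $R_\infty$. By \eqref{ideal} there is an $R_\infty$-linear surjection
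\[ M_\infty^{\oplus d}\to JM_\infty\cong J\otimes_{R_\infty}M_\infty. \]
Comparing minimal numbers of generators, we see that $J$ is generated by $d$ elements. Since $R_\infty/J=\bbT$ has dimension one, they form a regular sequence.

Part (3) holds for any reduced finite flat complete intersection over $\cO$; see \cite[\S5]{DDT97}.
\end{proof}

For odd $l$, the module $\wp/\wp^2$ is dual to the adjoint Selmer group defined by the chosen local conditions. So (3) equates the order of this group with a congruence number.

We finish with the analogue of \cite[Theorem 7.1]{Tho12}. For local lifts we use the relation $\sim$ of \cite[\S3]{Tho12}. Away from $l$, it means that the two lifts lie on a common irreducible component of the geometric generic fibre of the lifting ring. Above $l$, it means the same for a potentially crystalline lifting ring with fixed Hodge--Tate weights.

\begin{theorem}\label{lifting}
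Let $F$ be any imaginary CM field and let $l$ be any prime. Let $\rho:G_F\to\GL_n(\cO)$ be continuous and ramified at finitely many places. Suppose the following.
\begin{enumerate}
\item $\rho$ extends to $r:G_{F^+}\to\cG_n(\cO)$ with multiplier $\mu$ and $r^{-1}(\cG_n^0(\cO))=G_F$.
\item $\rhob|_{G_{F_\infty}}$ is absolutely irreducible. If $l=2$ and $n$ is even, some $A_c$ has a non-zero diagonal entry.
\item There is a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_n(\bbA_F)$, potentially unramified above $l$, whose Galois representation has a model $\rho'$ over $\cO$ with $\rhob'=\rhob$ and $\rho'|_{G_{F_v}}\sim\rho|_{G_{F_v}}$ for every finite place $v$.
\end{enumerate}
Then $\rho$ is automorphic.
\end{theorem}
\begin{proof}
We follow the reduction in \cite[\S7]{Tho12}. Automorphy descends along soluble CM extensions over which $\rho$ stays irreducible \cite[Lemma 1.4]{BLGHT11}, and $\sim$ is preserved by restriction. If $l=2$, we first adjoin $\sqrt{-1}$, which does not change $F_\infty$.

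The image of $(\rb,\epsilon)$ has an open subgroup isomorphic to $\bbZ_l$, so its Frattini subgroup is open. Therefore (2) is preserved by any totally real extension of $F^+$ which is linearly disjoint from a certain finite extension. After a soluble extension of this kind, we may assume that $F/F^+$ is unramified at all finite places, that $4\mid[F^+:\bbQ]$, that $\pi$ is unramified and $\rho$ crystalline above $l$, and that the places above $l$ and the ramified places of $\rho$ and $\pi$ are split over $F^+$.

By \cite{Lab11}, $\pi$ descends to a group $G$ as in Section 4. Let $S$ consist of the places just mentioned and one further split place, at which we take $U_v$ torsion-free. Take $U_v$ hyperspecial above $l$, and small enough at the other places of $S$ that $\pi$ contributes to $M$. Let $W$ be a lattice in the algebraic representation given by the weight of $\pi$, and take the identity idempotent.

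For $v\mid l$ let $R_v$ be the crystalline lifting ring of this weight. For the other $v\in S$ let it be the maximal reduced $\cO$-flat quotient of the lifting ring. These rings have the required dimensions \cite[\S3]{Tho12}.

The point $\rho'$ lies on a unique irreducible component of each $\Spec R_v$. Above $l$ this holds because the generic fibre is smooth \cite{Kis08}. Elsewhere it follows from the genericity of $\pi$ and local--global compatibility \cite[Lemma 1.3.2, Theorem 2.1.1]{BLGGT14}. After enlarging $\cO$, the components of $\Spec\Rloc$ are products of local components \cite[Lemma 3.3]{BLGHT11}. So $\rho'$ lies on a unique component of $\Spec\Rloc$, and $\rho$ lies on the same one. By Theorem \ref{RT}(1), $\rho$ defines a point of $\bbT$.
\end{proof}

\end{document}
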